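\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}{\sc Theorem}
\newtheorem{Lemma}[Theorem]{\sc Lemma}
\newtheorem{Proposition}[Theorem]{\sc Proposition}
\newtheorem{Corollary}[Theorem]{\sc Corollary}
\newtheorem{Definition}[Theorem]{\sc Definition}
\newtheorem{Example}[Theorem]{\sc Example}
\numberwithin{equation}{section}

\def\qed{\hfill$\diamondsuit$\medskip}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\begin{center}
{\bf\Large Exponential upper and lower bounds for the equations of border rank}

\vspace{5mm}
{\bf Claude. Autonomous unpublished manuscript}

\vspace{10mm}
{\underline{\bf Abstract}}
\end{center}

\vspace{3mm}
Draisma and Kuttler proved that the tensors of border rank at most $r$ are
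defined by equations of some degree $d(r)$ which depends neither on the number
of factors nor on their dimensions. Their proof gives no bound. We show that
$d(r)\leq \exp(O(r^4\log r))$, and that $d(r)\geq \exp(cr/\log r)$ for
infinitely many $r$. Equations of polynomial degree do not suffice even for
tensors with four factors. The upper bound comes from the fact that a tensor has
border rank at most $r$ as soon as its contractions to $(r+1)^2$ factors do. The
method used for the lower bound also gives formats in which a general tensor has
exponentially many minimal decompositions.

\newpage

\section{Introduction}

A matrix has rank at most $r$ exactly when its minors of order $r+1$ vanish. So
the condition is described by equations whose degree does not depend on the size
of the matrix. For tensors the corresponding closed condition is the following.

\begin{Definition}{\em
A {\em tensor with $n$ factors\/} is a multilinear form $T$ on a product
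$V_1\times\cdots\times V_n$ of vector spaces. It has {\em rank at most $r$\/} if
it is a sum of $r$ products $a_1(x_1)\cdots a_n(x_n)$ of linear forms. The
closure of the set of these tensors is denoted by $\sigma_r$, and its elements
are said to have {\em border rank at most $r$}.}
\end{Definition}

The variety $\sigma_r$ is the cone over a secant variety of a Segre variety. Its
equations give lower bounds in algebraic complexity theory \cite{BCS}, and they
are the invariants of mixture models in statistics. For an arbitrary number of
factors they are known only for very small $r$. Landsberg and Manivel \cite{LM}
showed that cubics define $\sigma_2$, Raicu \cite{Ra} that cubics generate its
ideal, and Qi \cite{Qi} that quartics define $\sigma_3$.

The general result is due to Draisma and Kuttler \cite{DK}. It says that the two
numbers in the next Definition are finite.

\begin{Definition}{\em
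A {\em contraction\/} of $T$ to a set $S$ of factors is a tensor obtained by
fixing the arguments $x_i$, $i\notin S$. We write $p(r)$ for the least $p$ such
that a tensor has border rank at most $r$ whenever all its contractions to at
most $p$ factors do. We write $d(r)$ for the least $d$ such that, for all $n$ and
all $V_1,\ldots,V_n$, the variety $\sigma_r$ is the zero set of polynomials of
degree at most $d$.}
\end{Definition}

The proof in \cite{DK} passes to infinitely many factors and uses Noetherianity
up to symmetry, and it does not bound either number. Sam's theorem \cite{Sa} on
the ideals of symmetric tensors of bounded rank is also proved by a Noetherian
argument. This leaves the problem of finding how fast $p(r)$ and $d(r)$ grow. In
the three cases $r\leq 3$ we have $d(r)=r+1$. On the other hand, numerical
computations of Hauenstein, Ikenmeyer and Landsberg \cite{HIL} indicate that some
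secant hypersurfaces of moderate size have very large degree. To our knowledge
neither an explicit upper bound valid for all $r$ nor a superpolynomial lower
bound for $d(r)$ has been proved.

In Section 2 we show that $2r\leq p(r)\leq (r+1)^2$. All but a few factors of the
tensor turn out to act by commuting matrices, and this allows us to extend an
approximate decomposition of one contraction to the whole tensor. The use of
commuting matrices for tensor rank goes back to Strassen \cite{St}; see also
\cite{Ko} and the flat extension method of \cite{BCMT}. Section 3 contains the
main result, that $d(r)$ is at most $\exp(O(r^4\log r))$ and is infinitely often
at least $\exp(cr/\log r)$. For the lower bound we construct secant varieties of
small codimension and exponential degree by a degeneration governed by a code.
Codes and degenerations were used to compute dimensions of secant varieties in
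\cite{CGG, Dr, AOP}, and degenerations were used to estimate their degrees in
\cite{SS, CDM}. Our degeneration places at each codeword a small tensor which has
several decompositions. We also need an identifiability theorem of Massarenti and
Mella \cite{MM}. In Section 4 the same construction is applied to count
decompositions of general tensors.

All vector spaces are complex and finite dimensional. A statement holds at a
{\em general\/} point if it holds on a dense Zariski open set. For a set $L$ of
factors we put $V_L=\bigotimes_{i\in L}V_i$ and $x_L=\bigotimes_{i\in L}x_i$, with
$V_\emptyset=\C$. Dividing the factors into two sets turns a tensor into a
bilinear form, called a {\em flattening}. Every flattening of an element of
$\sigma_r$ has rank at most $r$, and every contraction of it has border rank at
most $r$.

Let $\CO=\C[[\ep]]$, and let $K$ be its field of fractions. We use the standard
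description of border rank (see \cite{BCS}, Chapter 20): $T\in\sigma_r$ if and
only if there are $c_t\in K$ and $\C$-linear maps $a_{ti}:V_i\to\CO$ such that
\begin{equation}\label{approx}
\sum_{t=1}^r c_t\prod_i a_{ti}(x_i)\in T(x)+\ep\CO\qquad\mbox{for all }x.
\end{equation}
By changing the $c_t$ we can arrange that no $a_{ti}$ is zero modulo $\ep$.

\section{Contractions and Commuting Matrices}

We begin with a lemma which says that few arguments of a multilinear map need to
be varied in order to span its range.

\begin{Lemma}\label{span}
Let $\Phi:V_0\times\prod_{j\in J}V_j\to W$ be a multilinear map whose values span
$W$. For $B\subseteq J$ and $x\in\prod_{j\in J}V_j$ put
$$E_B(x)=\operatorname{span}\{\Phi(v,z): v\in V_0,\ z_j=x_j \mbox{ for all } j\notin B\},$$
and let $f(B)=\max_x\dim E_B(x)$. If $f(B\cup\{j\})=f(B)$ for all $j\in J$, then
$f(B)=\dim W$. Consequently there is a set $B$ with $|B|\leq\dim W-f(\emptyset)$
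such that $E_B(x)=W$ for general $x$.
\end{Lemma}

\noindent{\sc Proof:} The set $\Omega$ where $\dim E_B(x)=f(B)$ is open and dense.
For $x\in\Omega$ the hypothesis gives $E_{B\cup\{j\}}(x)=E_B(x)$. Hence
$E_B(x')\subseteq E_B(x)$ whenever $x'$ differs from $x$ in one coordinate. Fix
$x\in\Omega$. For general $y$, every point obtained by replacing some coordinates
of $x$ by those of $y$ lies in $\Omega$, because this is an open condition which
holds for $y=x$. Changing one coordinate at a time we get
$E_B(y)\subseteq E_B(x)$. So $\Phi(v,y)\in E_B(x)$ for general $y$, and then for
all $y$. Thus $E_B(x)=W$. For the last statement, start from the empty set and
add one index at a time as long as this increases $f$.
\qed

\begin{Proposition}\label{comm}
Let $T\neq0$ be a tensor with $n\geq 2r$ factors, all of whose contractions to at
most $2r$ factors have border rank at most $r$. Then there are a partition
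$\{1,\ldots,n\}=L\cup R\cup J$ with $|L|,|R|\leq r-1$, an integer $\rho\leq r$,
surjective linear maps $u:V_L\to\C^\rho$ and $w:V_R\to\C^\rho$, and linear maps
$X_j:V_j\to\Mat_\rho(\C)$, $j\in J$, such that

(i) $X_j(\xi_j)=I$ for some $\xi_j\in V_j$;

(ii) $X_i(V_i)$ commutes with $X_j(V_j)$ for $i\neq j$;

(iii) $T(x)=u(x_L)^{\rm t}\big(\prod_{j\in J}X_j(x_j)\big)w(x_R)$ for all $x$.
\end{Proposition}

\noindent{\sc Proof:} For disjoint sets $L,R$ regard $T$ as a bilinear form on
$V_L\times V_R$ which depends on the remaining arguments, and let $\rho(L,R)$ be
its maximal rank. This number is increasing in $L$ and in $R$, it is at most $r$
if $|L|+|R|\leq 2r$, and $\rho(\emptyset,\emptyset)=1$. Starting from empty sets,
add one new index to $L$ and another to $R$ as long as this can be done so as to
increase the rank. The process stops after at most $r-1$ steps. Let $J$ be the set
of unused indices and $\rho=\rho(L,R)$. Then $|J|\geq2$ and
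\begin{equation}\label{flat}
\rho(L\cup\{i\},R\cup\{j\})=\rho\qquad\mbox{for all distinct } i,j\in J.
\end{equation}

In particular $\rho(L\cup\{i\},R)=\rho$ for all $i\in J$. By Lemma \ref{span}, with
$V_0=V_L$ and $B=\emptyset$, the rows of all our bilinear forms together span a
subspace of $V_R^*$ of dimension $\rho$. The same holds for the columns. Therefore
$$T(x)=u(x_L)^{\rm t}M\big((x_j)_{j\in J}\big)w(x_R),$$
where $u,w$ are surjective and $M$ is a multilinear map into $\Mat_\rho(\C)$ whose
general value is invertible.

Write $M(z;y_i)$ for the value of $M$ when $z_i$ is replaced by $y_i$, and
similarly for two replacements. By (\ref{flat}) the matrix
$$\begin{pmatrix}M(z)&M(z;y_j)\\ M(z;y_i)&M(z;y_i,y_j)\end{pmatrix}$$
has rank at most $\rho$. So if $M(z)$ is invertible,
\begin{equation}\label{schur}
M(z;y_i,y_j)=M(z;y_i)M(z)^{-1}M(z;y_j).
\end{equation}
Fix $\xi$ with $M(\xi)$ invertible and put $X_j(y_j)=M(\xi;y_j)M(\xi)^{-1}$. Then
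(i) holds. The left side of (\ref{schur}) is symmetric in $i$ and $j$, and taking
$z=\xi$ gives (ii).

Number the elements of $J$ as $1,2,\ldots$, and let $z^k$ be obtained from $\xi$ by
replacing its first $k$ coordinates by those of $y$. For general $y$ all the
matrices $M(z^k)$ are invertible. For $i>k$, equation (\ref{schur}) with
$z=z^{k-1}$ and $j=k$ gives
$$M(z^k;y_i)M(z^k)^{-1}=M(z^{k-1};y_i)M(z^{k-1})^{-1}=\cdots=X_i(y_i).$$
Hence $M(z^{k+1})=X_{k+1}(y_{k+1})M(z^k)$. It follows that
$M(y)=\big(\prod_jX_j(y_j)\big)M(\xi)$ for general $y$, and so for all $y$.
Replacing $w$ by $M(\xi)w$ we have (iii).
\qed

The matrices $X_j$ need not be diagonalizable, and the border rank of $T$ may be
larger than $\rho$. So they do not by themselves give a decomposition of $T$. We
take instead an approximate decomposition of a suitable contraction, and show that
enough of the $X_j$ can be lifted to it.

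\begin{Theorem}\label{factors}
A tensor has border rank at most $r$ if and only if all its contractions to at
most $(r+1)^2$ factors have border rank at most $r$.
\end{Theorem}

\noindent{\sc Proof:} Only the `if' part needs proof. We may assume that $T\neq0$
and $n>(r+1)^2$, and we use the notation of Proposition \ref{comm}.

We first choose the contraction. For $G\subseteq J$ let $\CA(G)$ be the unital
algebra generated by the spaces $X_j(V_j)$, $j\in G$. Put $J_0=J$. For
$s=0,\ldots,r$ choose a minimal subset $G_s\subseteq J_s$ with
$\CA(G_s)=\CA(J_s)$, and put $J_{s+1}=J_s\setminus G_s$.

We claim that $|G_s|\leq r-1$. Otherwise take distinct
$j_1,\ldots,j_r\in G_s$. By minimality there are $v_l\in V_{j_l}$ for which
$I,X_{j_1}(v_1),\ldots,X_{j_r}(v_r)$ are linearly independent. Contract $T$ to
$L\cup R\cup\{j_1,\ldots,j_r\}$ using the vectors $\xi_j$. As $u$ and $w$ are
surjective, the flattening which separates $L\cup R$ from $\{j_1,\ldots,j_r\}$ has
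rank at least $r+1$. This contraction has at most $3r-2$ factors, so we have a
contradiction.

Let $G=G_0\cup\cdots\cup G_r$ and $S=L\cup R\cup G$. Then
$|S|\leq(r+3)(r-1)<(r+1)^2$, and
\begin{equation}\label{layers}
X_i(V_i)\subseteq\CA(G_s)\qquad\mbox{for all } i\notin S,\ 0\leq s\leq r.
\end{equation}
Let $T_S$ be the contraction to $S$ given by $x_i=\xi_i$, $i\notin S$. It has an
expression (\ref{approx}) in which no $a_{ti}$ is zero modulo $\ep$.

Consider $\CO^r$ as a ring under coordinatewise multiplication. For
$x\in\prod_{i\in S}V_i$ and $z\in\CO^r$ put
$$a_i(x_i)=(a_{1i}(x_i),\ldots,a_{ri}(x_i)),\qquad a(x)=\prod_{i\in S}a_i(x_i),
\qquad\lambda(z)=\sum_t c_tz_t.$$
Let $\Lambda\subseteq\CO^r$ be the $\CO$-module generated by all $a(x)$. It is free
of rank at most $r$, so $\overline\Lambda=\Lambda/\ep\Lambda$ has dimension at most
$r$. By (\ref{approx}) we have $\lambda(\Lambda)\subseteq\CO$. Thus $\lambda$
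induces a linear functional $\overline\lambda$ on $\overline\Lambda$, and
$\overline\lambda(\overline{a(x)})=T_S(x)$. Now define
$$\Psi(x)=\Big(\prod_{j\in G}X_j(x_j)\Big)w(x_R)u(x_L)^{\rm t},\qquad
\Phi(x)=\big(\overline{a(x)},\Psi(x)\big)\in\overline\Lambda\oplus\Mat_\rho(\C),$$
and let $W$ be the span of the values of $\Phi$. As $\tr\Psi(x)=T_S(x)$,
\begin{equation}\label{agree}
\overline\lambda(z)=\tr Z\qquad\mbox{for all }(z,Z)\in W.
\end{equation}

Apply Lemma \ref{span} to $\Phi$, with $V_0=V_L\otimes V_R$ and index set $G$. When
$x_j=\xi_j$ for $j\in G$, the matrices $\Psi(x)$ already span $\Mat_\rho(\C)$. So
$f(\emptyset)\geq\rho^2$, whereas $\dim W\leq r+\rho^2$. We obtain $B\subseteq G$
with $|B|\leq r$ such that, for general $\eta$, the space $W$ is spanned by the
vectors $\Phi(x)$ with
\begin{equation}\label{special}
x_j=\eta_j\qquad\mbox{for all } j\in G\setminus B.
\end{equation}
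We choose $\eta$ so that in addition all $X_j(\eta_j)$ are invertible and all
$a_j(\eta_j)$ are units of $\CO^r$. By Nakayama's lemma, the elements $a(x)$ with
$x$ satisfying (\ref{special}) generate $\Lambda$.

One of the $r+1$ disjoint sets $G_s$ does not meet $B$. Fix it, and for $j\in G_s$
and $v\in V_j$ put
$$b_j(v)=a_j(v)a_j(\eta_j)^{-1},\qquad Y_j(v)=X_j(v)X_j(\eta_j)^{-1}.$$
Suppose $x$ satisfies (\ref{special}), and let $x'$ be obtained from it by replacing
$x_j=\eta_j$ by $v$. Then $b_j(v)a(x)=a(x')$, and $Y_j(v)\Psi(x)=\Psi(x')$ by
Proposition \ref{comm}(ii). Therefore $b_j(v)\Lambda\subseteq\Lambda$, and left
multiplication by the pair $(b_j(v),Y_j(v))$ leaves $W$ invariant. The same is then
true of every element of the unital $\C$-algebra
$\mathcal{D}\subseteq\CO^r\times\Mat_\rho(\C)$ generated by these pairs.

The projection of $\mathcal{D}$ to $\Mat_\rho(\C)$ contains
$Y_j(\xi_j)=X_j(\eta_j)^{-1}$. Hence it contains $X_j(\eta_j)$, and hence
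$X_j(V_j)$, for every $j\in G_s$. So by (\ref{layers}) we can choose, for each
$i\notin S$, a linear map $a_i:V_i\to\CO^r$ with $(a_i(v),X_i(v))\in\mathcal{D}$ for
all $v$. For any $x_1,\ldots,x_n$ the product $z=\prod_{i=1}^na_i(x_i)$ now lies in
$\Lambda$, and
$$\Big(\overline z,\ \Big(\prod_{j\in J}X_j(x_j)\Big)w(x_R)u(x_L)^{\rm t}\Big)\in W.$$
By (\ref{agree}) and Proposition \ref{comm}(iii) we get
$\lambda(z)\in T(x)+\ep\CO$. This is an expression (\ref{approx}) for $T$.
\qed

\begin{Corollary}
A tensor of border rank $r\geq1$ has a contraction to at most $r^2$ factors whose
border rank is also $r$.
\end{Corollary}

\noindent{\sc Proof:} This is clear for $r=1$. For $r\geq2$ apply Theorem
\ref{factors} with $r-1$ in place of $r$.
\qed

The number of factors has to grow at least linearly with $r$.

\begin{Example}{\em
Take $n=2r$ and $V_i=\C^2$, write $x_i=(y_i,z_i)$, and let $T(x)$ be the coefficient
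of $s^r$ in $\prod_i(y_i+sz_i)$. The flattening which separates the first $r$
factors from the others has rank $r+1$. A contraction to fewer than $2r$ factors is
symmetric, so it is a binary form of degree at most $2r-1$. By Sylvester's theorem
it has border rank at most $r$. Hence $p(r)\geq2r$.}
\end{Example}

We leave open whether $p(r)=O(r)$.

\section{Degrees of Equations}

From now on it is convenient to regard tensors as elements of a tensor product
$\C^{n_1}\otimes\cdots\otimes\C^{n_k}$.

\begin{Theorem}\label{main} (Main Theorem)

(i) For every $r$ we have $d(r)\leq p^{\,pr^2}$, where $p=(r+1)^2$.

(ii) There is $c>0$ such that $d(r)\geq\exp(cr/\log r)$ for infinitely many $r$.

(iii) Let $q\geq2$ and $r=5(q^2-1)$. Every set of polynomials whose zero set is
$$\sigma_r\subset\C^{3q}\otimes\C^3\otimes\C^{5q}\otimes\C^q$$
contains a polynomial of degree at least $6^{(q^2-1)/(45q)}$.
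\end{Theorem}

Part (i) follows from Theorem \ref{factors} and B\'ezout's inequality. For the other
two parts we use that a variety of codimension $\kappa$ defined by equations of degree
$D$ has degree at most $D^\kappa$. So we look for secant varieties which nearly fill
their ambient space and have large degree. They come from the following objects.

Put $m_1=m_2=3$, $m_3=5$, and $m_i=1$ for $i>3$. Given $k\geq 4$ and positive integers
$q_1,\ldots,q_k$, let $Q=\prod_i\Z/q_i\Z$. Two points $\alpha,\beta\in Q$ are
{\em adjacent}, written $\alpha\sim\beta$, if they differ in exactly one coordinate.
That coordinate is denoted by $i(\alpha,\beta)$.

\begin{Definition}{\em
A set $\Gamma\subseteq Q$ is a {\em balanced code\/} if no two of its elements are
adjacent and if, for each $\alpha\notin\Gamma$, the list of numbers
$m_{i(\alpha,\gamma)}$, with $\gamma\in\Gamma$ and $\gamma\sim\alpha$, consists either
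of nine ones or of the three numbers $3,5,1$.}
\end{Definition}

\begin{Theorem}\label{degree}
Let $\Gamma$ be a balanced code with at least two elements. Put
$$e=1+\sum_i(m_iq_i-1),\qquad r=5(|\Gamma|-1).$$
Then $\sigma_r\subset\bigotimes_i\C^{m_iq_i}$ has codimension $5e$ and degree at least
$6^{|\Gamma|-1}$.
\end{Theorem}

The proof of this Theorem takes up the second half of the Section. We first deduce
the Main Theorem from it.

\medskip
\noindent{\sc Proof of Theorem \ref{main}:} (i) For $k\leq p$ the variety
$\sigma_r\subseteq(\C^r)^{\otimes k}$ is the closure of the image of a polynomial map of
degree at most $p$ in at most $pr^2$ variables. The preimage of a general affine
subspace of complementary dimension is given by at most $pr^2$ equations of degree at
most $p$. By B\'ezout's inequality it has at most $p^{\,pr^2}$ components, and each of
them is mapped to a point. So $\deg\sigma_r\leq p^{\,pr^2}$. An irreducible variety is
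the zero set of polynomials of degree at most its own degree (see \cite{He}). This
proves the bound for $(\C^r)^{\otimes k}$.

Next take $k\leq p$ factors of arbitrary dimensions. A tensor lies in $\sigma_r$ if and
only if the flattenings separating one factor from the rest have rank at most $r$, and
all its images in $(\C^r)^{\otimes k}$ under tensor products of linear maps lie in
$\sigma_r$. Indeed, under the first condition the tensor is in turn such an image of one
of these images. The first condition has degree $r+1$, so the bound holds here too.
Finally, contractions are linear maps, and Theorem \ref{factors} gives the bound for any
number of factors.

For (ii) and (iii), suppose that the variety of Theorem \ref{degree} is the zero set of
polynomials of degree at most $D$. Then $5e$ general linear combinations of them define
a variety of pure codimension $5e$, which has $\sigma_r$ as a component. B\'ezout's
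inequality gives
\begin{equation}\label{lower}
D\geq 6^{(|\Gamma|-1)/(5e)}=6^{\,r/(25e)}.
\end{equation}

(ii) Let $m\geq1$ and $n=9(2^m-1)$. Take $q_1=q_2=q_3=1$ and $n$ further coordinates
with $q_i=2$. Let $\Gamma$ be the kernel of the $m\times n$ matrix over $\Z/2\Z$ in which
every non-zero column occurs nine times. There is no zero column, so no two codewords
are adjacent. The image of any $\alpha\notin\Gamma$ equals exactly nine columns, so
$\alpha$ is adjacent to exactly nine codewords. Thus $\Gamma$ is balanced. Here
$r=5(2^{n-m}-1)$ and $e=n+9=O(\log r)$, and (\ref{lower}) gives the claim.

(iii) Take $(q_1,q_2,q_3,q_4)=(q,1,q,q)$ and
$\Gamma=\{\alpha:\alpha_1+\alpha_3+\alpha_4=0\}$. No two codewords are adjacent, and a
point outside $\Gamma$ is adjacent to exactly one codeword in each of the directions
$1,3,4$. So $\Gamma$ is balanced, with $|\Gamma|=q^2$ and $e=9q$. Now use (\ref{lower}).
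\qed

For Theorem \ref{degree} we need some facts about $3\times3\times5$ tensors. Let
$U_i=\C^{m_i}$ and $U=\bigotimes_iU_i$, so that $\dim U=45$. Let $P\cong\C^9$ be the space
of tuples $(u_1,\ldots,u_k)$ with $u_i\in U_i$, in which $u_i$ has first coordinate $1$
for $i\geq2$. The products $\bigotimes_iu_i$ form a dense subset of the rank one tensors.
For $y=(u_{ti})\in P^5$ put
$$\Sigma(y)=\sum_{t=1}^5u_{t1}\otimes\cdots\otimes u_{tk},$$
and define linear maps $D_i(y):U_i^5\to U$ by
$$D_i(y)(v_1,\ldots,v_5)=\sum_{t=1}^5u_{t1}\otimes\cdots\otimes u_{t,i-1}\otimes v_t
\otimes u_{t,i+1}\otimes\cdots\otimes u_{tk}.$$
Two decompositions of a tensor are called {\em different\/} if their summands span
different sets of lines. Part (i) of the next Lemma is classical (see \cite{HOOS}).

\begin{Lemma}\label{small}
(i) The map $\Sigma:P^5\to U$ is dominant, and its general fibre contains six different
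decompositions.

(ii) Suppose $m_{i_1},\ldots,m_{i_s}$ are nine ones, or the numbers $3,5,1$. Then for
general $y^1,\ldots,y^s\in P^5$ the map
$\big(D_{i_1}(y^1),\ldots,D_{i_s}(y^s)\big):\bigoplus_lU_{i_l}^5\to U$ is bijective.
\end{Lemma}

\noindent{\sc Proof:} (i) The five slices of a general element of $U$ span a general
five dimensional subspace $E\subset U_1\otimes U_2$. The Segre variety
$\mathbb{P}^2\times\mathbb{P}^2\subset\mathbb{P}^8$ has dimension four and degree six.
So $E$ contains exactly six lines of rank one matrices, and by the general position
theorem any five of them span $E$. Expanding the slices in each of these six bases gives
six different decompositions. The sums of five rank one tensors which do not all come
from $P$ lie in a set of dimension less than $45$, so a general tensor avoids them.

(ii) In both cases the domain has dimension $45$. In the first case the statement says
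that $45$ general rank one tensors span $U$, which is clear. In the second case we may
assume by symmetry that $i_1=1$ and $i_2=3$. The range of $D_3(y^2)$ is $E\otimes U_3$,
where $E$ is general by (i) and so contains only six rank one lines. The range of
$D_1(y^1)$ is $\bigoplus_t(U_1\otimes b_t)\otimes c_t$, where the $b_t\in U_2$ are general
and $c_1,\ldots,c_5$ is a basis of $U_3$. Since $(U_1\otimes b_t)\cap E=0$, these two
ranges span a space of dimension $25+15=40$. Five general rank one tensors span a
complement of it.
\qed

We also use the following result (\cite{MM}, Theorem 1.5; an earlier version is in
\cite{CM}). Let $X\subset\mathbb{P}^{N-1}$ be an irreducible non-degenerate variety of
dimension $e-1$ whose Gauss map is generically finite. If $(r+1)e\leq N$ and the variety
swept out by the spans of $r+1$ points of $X$ has the expected dimension $(r+1)e-1$, then
a general point in the span of $r$ general points of $X$ lies in the span of no other set
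of $r$ points of $X$. The condition on the Gauss map holds for every smooth non-linear
variety \cite{Za}, and in particular for our Segre varieties.

\medskip
\noindent{\sc Proof of Theorem \ref{degree}:} Write
$\C^{m_iq_i}=U_i\otimes\C^{q_i}$, and let $\delta_a$, $a\in\Z/q_i\Z$, be the standard basis
of $\C^{q_i}$. The ambient space is then a direct sum of blocks indexed by $Q$, each a
copy of $U$. Its dimension is $N=45|Q|$, and the cone of rank one tensors in it has
dimension $e=9+\sum_im_i(q_i-1)$.

To each $\gamma\in\Gamma$ we attach the parameters
$$y_\gamma=(u_{\gamma ti})\in P^5,\qquad
v_{\gamma\alpha}=(v_{\gamma\alpha t})_{t=1}^5\in U_{i(\alpha,\gamma)}^5\quad(\alpha\sim\gamma),$$
and the five rank one tensors
\begin{equation}\label{terms}
\tau_{\gamma t}=\bigotimes_{i=1}^k\Big(u_{\gamma ti}\otimes\delta_{\gamma_i}
+\ep\sum_{\alpha\sim\gamma,\ i(\alpha,\gamma)=i}v_{\gamma\alpha t}\otimes\delta_{\alpha_i}\Big),
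\qquad1\leq t\leq5.
\end{equation}
Here $\ep$ is a complex number. Each $\tau_{\gamma t}$ has $e$ parameters, and for fixed
$\ep\neq0$ it runs through a dense set of rank one tensors. As $\Gamma$ is balanced, for
each $\alpha\notin\Gamma$ the vectors $v_{\gamma\alpha}$ have $45$ coordinates altogether.
Counting the parameters in these two ways gives $5|\Gamma|e=N$.

For $\ep\neq0$ let $\Delta_\ep$ be the linear automorphism which fixes the blocks indexed
by $\Gamma$ and divides all other blocks by $\ep$. The block $\beta$ of $\tau_{\gamma t}$
is divisible by $\ep^l$, where $l$ is the number of coordinates in which $\beta$ and
$\gamma$ differ. So
$$F_\ep(y,v)=\Delta_\ep\sum_{\gamma,t}\tau_{\gamma t}$$
is a polynomial in $(y,v,\ep)$, and the blocks of $F_0$ are
\begin{equation}\label{triangle}
F_0(y,v)_\gamma=\Sigma(y_\gamma)\quad(\gamma\in\Gamma),\qquad
F_0(y,v)_\alpha=\sum_{\gamma\sim\alpha}D_{i(\alpha,\gamma)}(y_\gamma)v_{\gamma\alpha}
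\quad(\alpha\notin\Gamma).
\end{equation}
Call $y=(y_\gamma)$ {\em regular\/} if the differential of $\Sigma$ is invertible at each
$y_\gamma$ and, for each $\alpha\notin\Gamma$, the second formula in (\ref{triangle}) is an
invertible linear function of $(v_{\gamma\alpha})_\gamma$. By Lemma \ref{small} a general
$y$ is regular. At a regular $y$ the Jacobian matrix of $F_0$ is block triangular with
invertible diagonal blocks. Hence $F_\ep$ is dominant for small $\ep$, and
$\dim\sigma_{r+5}=N=(r+5)e$. Since $\dim\sigma_{s+1}\leq\dim\sigma_s+e$ for all $s$, it
follows that $\dim\sigma_s=se$ for all $s\leq r+5$. So $\sigma_r$ has codimension $5e$.
Moreover, by the result of \cite{MM} quoted above,
\begin{equation}\label{unique}
\mbox{a general element of $\sigma_r$ has only one decomposition with $r$ terms.}
\end{equation}

Now we remove one codeword $\gamma_0$. Fix a general value of $y_{\gamma_0}$, so that $y$
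is regular for general $y'=(y_\gamma)_{\gamma\neq\gamma_0}$. Let $H$ be the direct sum of
the block $\gamma_0$ and, in each block $\alpha\sim\gamma_0$, of the range of
$D_{i(\alpha,\gamma_0)}(y_{\gamma_0})$. Then $\dim H=5e$. Let $\pi$ be the quotient map
onto $\C^N/H$, let $\theta\in\C^{re}$ denote all the parameters attached to the codewords
other than $\gamma_0$, and put
$$F'_\ep(\theta)=\pi\Delta_\ep\sum_{\gamma\neq\gamma_0}\sum_t\tau_{\gamma t}.$$
The map $F'_0$ has the triangular form (\ref{triangle}), with the block $\gamma_0$ and the
terms involving $\gamma_0$ omitted and the other blocks taken modulo $H$. Its diagonal
blocks are again invertible when $y$ is regular.

Take a general $z_0\in\C^N/H$, and consider the equation $F_0'(\theta)=z_0$. The equations
$\Sigma(y_\gamma)=(z_0)_\gamma$, $\gamma\neq\gamma_0$, are independent of each other, and
each has six different solutions. All the resulting choices of $y'$ make $y$ regular. This
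is because the other values of $y'$ form a set of dimension less than $45(|\Gamma|-1)$,
whose image in $U^{|\Gamma|-1}$ is not dense. For each choice the remaining equations
determine the vectors $v_{\gamma\alpha}$ uniquely. We have therefore found
$\nu=6^{|\Gamma|-1}$ solutions $\theta^1,\ldots,\theta^\nu$, and the Jacobian matrix of
$F'_0$ is invertible at each of them.

By the implicit function theorem they extend to holomorphic solutions $\theta^l(z,\ep)$ of
$F'_\ep(\theta)=z$, for $z$ in a ball around $z_0$ and $\ep$ small. At $(z_0,0)$ the terms
(\ref{terms}) are $\bigotimes_iu_{\gamma ti}$ placed in the block $\gamma$, so the $\nu$
solutions give $\nu$ different sets of $r$ lines. By continuity this remains true near
$(z_0,0)$. Fix a small $\ep\neq0$, and let $T^l(z)\in\sigma_r$ be the sum of the $r$ terms
given by $\theta^l(z,\ep)$.

Each map $z\mapsto\theta^l(z,\ep)$ is a local biholomorphism, and the parameters $\theta$
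map dominantly to $\sigma_r$. So for $z$ outside a nowhere dense set, (\ref{unique}) applies
to all the tensors $T^l(z)$. They are then pairwise distinct, since they are given by
different decompositions. As $\dim\sigma_r=\dim\C^N/H$, we can also choose $z$ so that the
affine subspace $(\pi\Delta_\ep)^{-1}(z)$ meets $\sigma_r$ in a finite set. This set
contains $T^1(z),\ldots,T^\nu(z)$. Therefore $\deg\sigma_r\geq\nu$.
\qed

\section{Decompositions of General Tensors}

A tensor product is called {\em perfect\/} if its dimension is $Re$, where $e$ is the
dimension of the cone of rank one tensors and $R$ is the rank of a general tensor. A general
tensor then has finitely many decompositions with $R$ terms. Their number was computed in
many small cases by Hauenstein, Oeding, Ottaviani and Sommese \cite{HOOS}. Balanced codes give
infinite families in which it is exponential in $R$.

\begin{Theorem}
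Let $\Gamma$ be a balanced code with at least two elements, and let $R=5|\Gamma|$. Then
$\bigotimes_i\C^{m_iq_i}$ is perfect, and a general tensor in it has rank $R$ and at least
$6^{R/5}$ different decompositions with $R$ terms. In particular, for $q\geq 2$ a general
element of $\C^{3q}\otimes\C^3\otimes\C^{5q}\otimes\C^q$ has rank $5q^2$ and at least
$6^{q^2}$ minimal decompositions.
\end{Theorem}

\noindent{\sc Proof:} We saw in the proof of Theorem \ref{degree} that $\sigma_R$ is the whole
space and has dimension $Re$. By (\ref{triangle}) and Lemma \ref{small}, a general fibre of
$F_0$ contains $6^{|\Gamma|}$ points with $y$ regular which give different sets of lines. As
before, they persist as solutions of $F_\ep(y,v)=z$ for a fixed small $\ep\neq0$ and all $z$
in a ball. So the tensors $\Delta_\ep^{-1}z$, which fill an open set, have at least
$6^{|\Gamma|}$ different decompositions. The number of decompositions is constant on a dense
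Zariski open set, and this set meets our open set. For the last statement take the code used
for Theorem \ref{main}(iii).
\qed

We end with two limits of these results. First, the upper bound in Theorem \ref{main} concerns
equations which define $\sigma_r$ as a set. We have not shown that the ideals of the varieties
$\sigma_r$ are generated in a degree depending only on $r$, a question raised in \cite{DK}. The
lower bounds do apply to generators of the ideals, so no such degree can be polynomial in $r$.
Second, the construction of Section 3 needs at least four factors. It does not decide whether
equations of polynomial degree define border rank for tensors with three factors.

\end{document}
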